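\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\bdim}{\mathsf{bdim}}
\newcommand{\dtw}{\mathsf{dtw}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\cl}[1]{\langle #1\rangle}

\title{A Linear Erd\H{o}s--P\'osa Theorem for Directed Cycles\\ through Bidimensionality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that directed cycles have the \emph{linear} Erd\H{o}s--P\'osa property in every proper minor-closed class: \textsl{if the underlying graph of a digraph is $K_t$-minor-free, then its minimum feedback vertex set is at most $f(t)$ times as large as its maximum packing of vertex-disjoint directed cycles.} The proof is algorithmic. We also approximate the minimum feedback vertex set of these digraphs in polynomial time within a factor of $28$, whatever the fixed value of $t$. Earlier constant-factor results concerned planar and bounded-genus digraphs.
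Our starting point is the theorem of Thilikos and Wiederrecht that the apices and vortices of the Graph Minors Structure Theorem form a set of bounded \emph{bidimensionality}. We show that a feedback vertex set of bounded bidimensionality forces bounded directed treewidth, and we treat the remaining surface parts by homology. The linear bound does not extend to arc-disjoint cycles or to vertex weights: both versions fail already at treewidth four.
\end{abstract}

\section{Introduction}

Many covering problems on graphs have a natural packing problem as their dual, and a recurring question is how far apart the two optima can be. For a digraph $D$, let $\nu(D)$ be the maximum number of vertex-disjoint directed cycles. Let $\tau(D)$ be the minimum size of a \emph{feedback vertex set}, that is, a set of vertices meeting every directed cycle. The linear relaxations of the two problems have a common value $\tau^*(D)$, and $\nu\le\tau^*\le\tau$.

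For undirected cycles, Erd\H{o}s and P\'osa \cite{EP} proved the tight bound $\tau=\Ocal(\nu\log\nu)$. Bienstock and Dean \cite{BD} showed that the logarithm disappears once a minor is excluded (see also \cite{FST}). One explanation is that such graphs have treewidth $\Ocal(\sqrt\nu)$, so separators are much cheaper than the packing.

For directed cycles, even the existence of a bound was a conjecture of Younger until Reed, Robertson, Seymour, and Thomas proved it \cite{RRST}; see \cite{CILNS} for recent quantitative progress. As observed by Alon (see \cite{RRST}), the bound is $\Omega(\nu\log\nu)$. Seymour \cite{Sey} proved that $\tau=\Ocal(\tau^*\log\tau^*\log\log\tau^*)$, and Even, Naor, Schieber, and Sudan \cite{ENSS} gave a matching algorithm. Every constant approximation ratio for $\tau$ is excluded under the Unique Games Conjecture \cite{Sve} and, according to a recent preprint, already under $\mathsf P\ne\mathsf{NP}$ \cite{OAI}.

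Planar digraphs behave better. The results of Reed and Shepherd \cite{RS} and of Goemans and Williamson \cite{GW} give $\tau=\Ocal(\nu)$, and Schlomberg, Thiele, and Vygen \cite{STV} obtained $\tau\le12\nu$. For bounded genus, constant-factor algorithms were given in \cite{STV} for packing and by Sun \cite{Sun} for covering, with ratios that grow with the genus. This leads to the following question:
\begin{equation}\label{question}
\begin{minipage}{13.5cm}
\textsl{Is $\tau(D)=\Ocal(\nu(D))$ whenever the underlying graph of $D$ excludes a fixed minor, and can the two parameters then be approximated within a constant factor?}
\end{minipage}
\end{equation}
To our knowledge both parts were open. The separator argument is not available: an acyclic orientation of a grid has large treewidth and $\nu=0$, and the directed treewidth of a cylindrical grid is linear in $\nu$.

\subsection{Our contribution}

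We answer both parts of \eqref{question} affirmatively. We call a digraph $K_t$-minor-free, planar, and so on, if its underlying graph is. A \emph{$c$-certificate} for $D$ is a feedback vertex set $F$ together with a family $\mathcal C$ of vertex-disjoint directed cycles such that $|F|\le c|\mathcal C|$. Both $F$ and $\mathcal C$ are then within a factor $c$ of optimal.

\begin{theorem}\label{main}
There is a function $f_{\ref{main}}\colon\N\to\N$ such that every $K_t$-minor-free digraph $D$ satisfies
\[\tau(D)\le f_{\ref{main}}(t)\cdot\nu(D).\]
Moreover, for fixed $t$, an $f_{\ref{main}}(t)$-certificate can be found in polynomial time.
\end{theorem}

By Alon's bound, a minor-closed class therefore admits a linear bound if and only if it is proper, and $f_{\ref{main}}$ must be unbounded. The approximation ratio for $\tau$, however, need not depend on $t$.

\begin{theorem}\label{approx}
For every fixed $t$ there is a polynomial-time algorithm that, given a $K_t$-minor-free digraph $D$, finds a feedback vertex set of size at most $28\,\tau(D)$.
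\end{theorem}

\paragraph{Bidimensionality.}
Let $X$ be a set of vertices of a graph $G$. An \emph{$X$-minor} of $G$ is a minor with a model in which every branch set meets $X$. Thilikos and Wiederrecht \cite{TW} define the \emph{bidimensionality} $\bdim(G,X)$ to be the largest $k$ such that the $(k\times k)$-grid is an $X$-minor of $G$. Their key idea is that the apices and vortices in the Graph Minors Structure Theorem (GMST) can be treated together as one set of bounded bidimensionality, whose deletion leaves a graph on a surface.

Such a set may be arbitrarily large, so we cannot afford to delete it. Nevertheless, its effect on directed cycles is small. We write $\bdim(D,X)$ for the bidimensionality of $X$ in the underlying graph of $D$.

\begin{theorem}\label{modulator}
There is a function $f_{\ref{modulator}}\colon\N\to\N$ such that, for every digraph $D$ and every $X\subseteq V(D)$ with $\bdim(D,X)\le b$,
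\[\tau(D)\le\tau(D-X)+f_{\ref{modulator}}(b)\cdot\nu(D).\]
\end{theorem}

\paragraph{Surfaces.}
The GMST also produces non-orientable surfaces, so we derive what we need for all surfaces directly from the planar case. We show that $\tau=\Ocal(g^3+1)\cdot\nu$ in Euler genus $g$ (Theorem~\ref{surfaceEP}). We also give an $8$-approximation for the \emph{weighted} feedback vertex set problem on every fixed surface (Theorem~\ref{surfaceapprox}). Unlike the ratio in \cite{Sun}, it is independent of the surface; the exponent of our running time is not.

\paragraph{Arcs and weights.}
In planar digraphs, the arc versions of $\tau$ and $\nu$ are equal \cite{LY}, and the vertex-weighted relaxation has a constant integrality gap \cite{GW}. Neither fact extends to proper minor-closed classes, even up to a constant factor.

\begin{theorem}\label{lower}
For every $m\ge2$ there are digraphs $D_1$ and $D_2$, whose underlying graphs have treewidth at most $4$, such that
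\begin{enumerate}
\item $D_1$ has at most $m^{m-1}$ arc-disjoint directed cycles, but at least $m^m/2$ arcs are needed to meet all of its directed cycles, and
\item $D_2$ has $n=\Ocal(m^m)$ vertices and has vertex weights for which the linear relaxation of the feedback vertex set problem has integrality gap at least $m/2=\Omega(\log n/\log\log n)$.
\end{enumerate}
\end{theorem}

\subsection{Outline of the proof and organization of the paper}

We process the tree decomposition given by the GMST from the leaves. In each torso we first destroy the directed cycles of the surface part. The apices and vortices then form a feedback vertex set of bounded bidimensionality. Such a set cannot meet all the cycles of a large cylindrical grid, so what remains has bounded directed treewidth, and there a greedy argument suffices.

Section~\ref{prelim} collects the known results that we use. Section~\ref{bidim} treats feedback vertex sets of bounded bidimensionality, Section~\ref{surfaces} treats surfaces, and Section~\ref{lowersec} proves Theorem~\ref{lower}. Theorems~\ref{main} and~\ref{approx} are proved in Section~\ref{together}.

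\section{Decompositions and grids}\label{prelim}

Digraphs are finite and may contain two opposite arcs. In a digraph, \emph{cycle} means directed cycle, and a \emph{packing} is a family of vertex-disjoint cycles. Every closed directed walk of positive length contains a cycle. A vertex with a loop belongs to every feedback vertex set and can be packed on its own. We can therefore always remove such vertices first, and we prove all statements for loopless digraphs.

We build solutions by \emph{peeling}. We start with $R=V(D)$. A \emph{step} chooses $U\subseteq R$ and a set $F$ that meets every cycle of $D[R]$ that meets $U$, and replaces $R$ by $R\setminus U$. We stop when $D[R]$ is acyclic. The chosen sets $U$ are disjoint, which gives the following.

\begin{observation}\label{peel}
If $(U_1,F_1),\dots,(U_p,F_p)$ are the steps of a peeling, then $\bigcup_iF_i$ is a feedback vertex set of $D$. Packings of the digraphs $D[U_i]$ combine to a packing of $D$, and $\sum_i\tau(D[U_i])\le\tau(D)$.
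\end{observation}

\subsection{The structure theorem}

Let $(T,\beta)$ be a tree decomposition of a graph $G$. The \emph{adhesion sets} of a node $u$ are the sets $\beta(u)\cap\beta(u')$ for the neighbors $u'$ of $u$. The \emph{torso} $G_u$ arises from $G[\beta(u)]$ by turning each of them into a clique.

\begin{proposition}[\cite{TW}]\label{gmst}
For every $t$ there is $b\ge1$ such that every $K_t$-minor-free graph $G$ has a tree decomposition $(T,\beta)$ and sets $X_u\subseteq\beta(u)$ for which, at every node $u$,
\begin{enumerate}
\item $\bdim(G_u,X_u)\le b$ and $G_u-X_u$ has Euler genus at most $b$, and
\item every adhesion set of $u$ has at most $b$ vertices, at most three of which lie outside $X_u$.
\end{enumerate}
For fixed $t$, these can be computed in polynomial time.
\end{proposition}

This is \cite[Theorem 1.1]{TW} in the refined form given by \cite[Lemmas 2.3 and 3.9]{TW}, with $X_u$ consisting of the apices and all vertices of the vortices. The first of these lemmas is stated for graphs excluding Dyck-grids. It applies here because Dyck-grids of large enough genus and order contain $K_t$ as a minor \cite[Proposition 1.3]{TW}.

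\begin{observation}\label{torso}
If $X\subseteq\beta(u)$, then $\bdim(G,X)\le\bdim(G_u,X)$.
\end{observation}

\begin{proof}
If $Y$ is connected in $G$ and meets $\beta(u)$, then $Y\cap\beta(u)$ is connected in $G_u$. Apply this to each branch set of an $X$-minor and to each union of two adjacent branch sets.
\end{proof}

We use two facts on undirected grids; see also \cite[Propositions 3.6 and 3.3]{TW}.

\begin{proposition}[\cite{DFHT}]\label{central}
If $Y$ is a set of $\ell^4$ vertices in the central $((k-2\ell)\times(k-2\ell))$-subgrid of the $(k\times k)$-grid $\Gamma$, then $\bdim(\Gamma,Y)\ge\ell$.
\end{proposition}

\begin{proposition}[\cite{DHT}]\label{wall}
There is a constant $c$ such that every graph of treewidth more than $cr(g+1)$ embedded in a surface of Euler genus $g$ contains an $r$-wall drawn in a closed disc bounded by its perimeter.
\end{proposition}

\subsection{Directed treewidth and planar digraphs}

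\paragraph{Directed treewidth.}
An \emph{arboreal decomposition} \cite{JRST} of $D$ consists of a rooted tree $T$, a partition $(W_r)_{r\in V(T)}$ of $V(D)$, and a set $Z_e\subseteq V(D)$ for each edge $e$ of $T$. Let $S_r$ be the union of the parts in the subtree rooted at $r$. If $e$ joins $r$ to its parent, then $S_r$ must be disjoint from $Z_e$, and no directed walk of $D-Z_e$ may leave $S_r$ and return to it. The \emph{bag} of $r$ is the union of $W_r$ and the sets $Z_e$ for the edges $e$ at $r$. The \emph{width} is the largest size of a bag minus one, and $\dtw(D)$ is the minimum width.

\begin{proposition}[\cite{JRST}]\label{jrst}
For fixed $w$, an arboreal decomposition of width at most $3w+1$ of a digraph $D$ with $\dtw(D)<w$ can be found in polynomial time.
\end{proposition}

\paragraph{Cylindrical grids.}
The \emph{cylindrical grid of order $k$} has vertex set $\{1,\dots,k\}\times\Z_{2k}$. Its $i$-th \emph{ring} is the cycle formed by the arcs $(i,j)\to(i,j+1)$. Its other arcs are $(i,j)\to(i+1,j)$ for odd $j$ and $(i+1,j)\to(i,j)$ for even $j$. A \emph{butterfly minor} is obtained from a subdigraph by repeatedly contracting an arc that is the only arc leaving its tail or the only arc entering its head.

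\begin{proposition}[Directed Grid Theorem \cite{KK}]\label{dgt}
There is a function $f_{\ref{dgt}}\colon\N\to\N$ such that every digraph $D$ with $\dtw(D)\ge f_{\ref{dgt}}(k)$ has the cylindrical grid of order $k$ as a butterfly minor.
\end{proposition}

Our base case is the following.

\begin{proposition}[\cite{GW,STV}]\label{planar}
In a planar digraph with non-negative vertex weights, a feedback vertex set of weight at most three times the fractional optimum can be found in polynomial time. In a planar digraph $D$, a packing of size at least $\tau^*(D)/5$ can be found in polynomial time. In particular, so can a $15$-certificate.
\end{proposition}

\section{Bidimensionality and directed treewidth}\label{bidim}

\begin{lemma}\label{key}
If $X$ is a feedback vertex set of $D$ and $\bdim(D,X)\le b$, then
\[\dtw(D)<f_{\ref{key}}(b):=f_{\ref{dgt}}\bigl(8(b+1)^4\bigr).\]
\end{lemma}

\begin{proof}
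Let $\ell=b+1$ and $k=8\ell^4$. If the lemma fails, then the cylindrical grid $H$ of order $k$ is a butterfly minor of $D$. For $v\in V(H)$, let $B_v$ be the set of vertices contracted to $v$. These sets form a minor model of the underlying graph of $H$ in that of $D$.

Undoing a butterfly contraction turns a cycle into a cycle. Hence every cycle $C$ of $H$ yields a cycle of $D$ inside $\bigcup_{v\in V(C)}B_v$. It follows that $Y=\{v\mid B_v\cap X\ne\emptyset\}$ meets every ring of $H$. By composing models, $\bdim(H,Y)\le\bdim(D,X)\le b$.

Choose one vertex of $Y$ on each of the rings $\ell+1,\dots,k-\ell$. Each of the $2k$ cyclic intervals of $k$ consecutive columns spans a $(k\times k)$-grid. Each chosen vertex lies in the central $((k-2\ell)\times(k-2\ell))$-subgrid of exactly $k-2\ell$ of these grids. As $k-2\ell\ge k/2$, one central subgrid contains at least
\[\frac{(k-2\ell)^2}{2k}\ge\frac k8=\ell^4\]
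chosen vertices. Proposition~\ref{central} gives $\bdim(H,Y)\ge b+1$, a contradiction.
\end{proof}

The first part of the next lemma is a standard argument; see \cite{AKKW}.

\begin{lemma}\label{bounded}
For fixed $w$, given $D$ with $\dtw(D)<w$, we can find in polynomial time \textup{(i)} a $(3w+2)$-certificate and \textup{(ii)} a feedback vertex set of size at most $2\tau(D)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{jrst} we have an arboreal decomposition whose bags have size at most $k=3w+2$. A cycle that meets $S_r$ and avoids the bag of $r$ meets $S_{r'}$ for some child $r'$ of $r$. It avoids $Z_{rr'}$, so it lies within $S_{r'}$. We peel and use Observation~\ref{peel}.

(i) Take a deepest node $r$ such that $D[R\cap S_r]$ has a cycle. Let $U=R\cap S_r$, let $F$ be the bag of $r$, and pack one cycle of $D[U]$. This is a valid step, and it spends at most $k$ vertices on one cycle.

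(ii) Feedback vertex sets of size less than $k$ can be found by exhaustive search. If $\tau(D[R])<k$, finish with $U=R$ and a minimum feedback vertex set of $D[R]$. Otherwise take a deepest $r$ such that $U=R\cap S_r$ satisfies $\tau(D[U])\ge k$. Let $F$ consist of the bag of $r$ and a minimum feedback vertex set of $D[R\cap S_{r'}]$ for each child $r'$. The sets $S_{r'}$ are disjoint, so $|F|\le k+\tau(D[U])\le2\tau(D[U])$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{modulator}]
Let $F$ be a minimum feedback vertex set of $D-X$. Then $X$ is a feedback vertex set of $D-F$, and $\bdim(D-F,X)\le b$. Lemmas~\ref{key} and~\ref{bounded} give $\tau(D-F)\le(3f_{\ref{key}}(b)+2)\,\nu(D)$.
\end{proof}

\section{Digraphs on surfaces}\label{surfaces}

Throughout this section the surface is fixed, and an embedding can be computed in linear time \cite{Moh}. Opposite arcs are drawn as parallel curves. A \emph{flow} in a graph with oriented edges is a real function on the edges that is conserved at every vertex. Negative values are allowed, and a cycle is identified with its $0/1$ flow. A flow in an embedded graph has a homology class.

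Both results of this section delete vertices until the following lemma applies to every strong component.

\begin{lemma}\label{null}
Let $K$ be a strongly connected digraph embedded in a surface $\Sigma$, possibly with boundary. If every cycle of $K$ is zero in $H_1(\Sigma;\Z_2)$, then $K$ is planar.
\end{lemma}

\begin{proof}
An ear decomposition shows that the directed cycles of $K$ span its cycle space over any field. So, for a regular neighborhood $N$ of $K$, the map $H_1(N;\Z_2)\to H_1(\Sigma;\Z_2)$ is zero. Hence the intersection form of $N$ modulo $2$ vanishes. The rank of this form is the Euler genus of $N$, so $N$ is a sphere with holes.
\end{proof}

Arcs between different strong components lie on no cycle. Thus Proposition~\ref{planar} applies as soon as all strong components are planar.

\subsection{The homology polytope}

The argument below combines several known ideas: face potentials \cite{Has}, the polytope of homology classes of feasible flows \cite{CEN}, and the geometry of numbers, which was applied to embedded graphs in \cite{Sch,BDHL}.

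Let $D$ be embedded in a surface of Euler genus $g$. Remove a small open disc away from $D$ to obtain $\Sigma^\circ$, and glue in a M\"obius band to obtain a closed non-orientable surface $\Sigma$. The group $H_1(\Sigma^\circ;\Z)$ is free. The group $H_1(\Sigma;\Z)$ arises from it by adding a generator $\mu$ and the relation $2\mu=[\partial\Sigma^\circ]$. Therefore
\begin{equation}\label{inject}
H_1(\Sigma^\circ;\Z)\to H_1(\Sigma;\R)\quad\text{is injective.}
\end{equation}

Let $\widetilde\Sigma$ be the orientable double cover of $\Sigma$, let $\iota$ be its orientation-reversing deck involution, and let $\widetilde D$ be the preimage of $D$. We regard $\Lambda=H_1(\widetilde\Sigma;\Z)\cong\Z^{2g}$ as a lattice in $H_1(\widetilde\Sigma;\R)$. A flow $x$ in $D$ lifts to an $\iota$-invariant flow $\widetilde x$ in $\widetilde D$, whose class we denote by $\cl x$. If $x$ is integral, then $\cl x\in\Lambda$.

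A \emph{unit circulation} is a non-negative flow whose total inflow at each vertex is at most $1$. For an induced subdigraph $D'$ of $D$, we define
\[P(D')=\{\cl x\mid x\text{ is a unit circulation in }D'\}.\]
This is a polytope with $0\in P(D')\subseteq P(D)$. Its linear span is generated by the lattice vectors $\cl C$ for the cycles $C$ of $D'$. We show that a divisible point of the polytope gives a packing, while a thin direction gives a small hitting set.

\begin{lemma}\label{pack}
Let $k\ge1$. If $P(D)$ contains a non-zero point of $2k\Lambda$, then $D$ has $k$ disjoint cycles.
\end{lemma}

\begin{proof}
Let $m=2k$, let $x$ be a unit circulation with $0\ne\cl x\in m\Lambda$, and orient $\widetilde\Sigma$. For a curve $\gamma$ in general position, let $\widetilde x(\gamma)$ be the sum of $\pm\widetilde x(e)$ over its crossings with arcs $e$, with a plus sign for crossings from right to left. For closed $\gamma$ this is the intersection number of $\cl x$ and $\gamma$. It thus lies in $m\Z$. Since the intersection form is non-degenerate, it is non-zero for some closed $\gamma$.

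Consequently there is a function $h$ from the faces of $\widetilde D$ to the circle $\R/m\Z$ such that
\begin{equation}\label{potential}
h(\mathrm{left}(e))=h(\mathrm{right}(e))+\widetilde x(e)\qquad\text{for every arc $e$ of $\widetilde D$.}
\end{equation}
As $\iota$ exchanges left and right, $h+h\circ\iota$ has the same value on both sides of every arc, so it is constant. After adding a constant to $h$ we may assume that $h\circ\iota=-h$.

For an arc $e$, let $I_e=\{h(\mathrm{right}(e))+s\mid0<s<\widetilde x(e)\}$. For a vertex $v$, let $J_v$ be the union of the sets $I_e$ over the arcs at $v$. Then $I_{\iota e}=-I_e$ and $J_{\iota v}=-J_v$. Call $\theta\in\R/m\Z$ \emph{generic} if it is not a value of $h$, and for generic $\theta$ let $A_\theta=\{e\mid\theta\in I_e\}$.

Go once around a vertex $v$, counterclockwise. The value of $h$ moves up through $I_e$ at each outgoing arc and down through $I_e$ at each incoming arc. By conservation, this motion lifts to a closed walk in $\R$, and its total length is at most $2$. Hence:
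\begin{itemize}
\item[(a)] $A_\theta$ has equally many arcs entering and leaving $v$, and
\item[(b)] any two points of $J_v$ are at distance less than $1$ on the circle.
\end{itemize}

Moreover, $A_\theta\ne\emptyset$. Otherwise, lift $h$ to real values in $(\theta,\theta+m)$. Then \eqref{potential} holds over $\R$, so $\widetilde x(\gamma)=0$ for all closed $\gamma$, a contradiction. By (a), $A_\theta$ contains a cycle. Its projection is a closed walk of $D$ and contains a cycle $C_\theta$.

Suppose that $C_\theta$ and $C_{\theta'}$ share a vertex. For a suitable lift $v$ of that vertex, $\theta\in J_v$ and $\theta'\in J_v\cup(-J_v)$. By (b), one of $\theta-\theta'$ and $\theta+\theta'$ is at distance less than $1$ from $m\Z$.

Choose $\theta_0\in(0,1)$ so that $\theta_i=\theta_0+i$ is generic for $0\le i<k$. For $i\ne j$ we have $1\le|\theta_i-\theta_j|\le k-1$ and $1<\theta_i+\theta_j<2k-1$. So the cycles $C_{\theta_0},\dots,C_{\theta_{k-1}}$ are disjoint.
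\end{proof}

The \emph{width} of a compact set $K$ along a linear function $a$ is $\max_Ka-\min_Ka$.

\begin{lemma}\label{hit}
Let $a$ be a linear function that is integral on $\Lambda$, and let $P(D')$ have width $W$ along $a$. Then some set of at most $W$ vertices meets every cycle $C$ of $D'$ with $a(\cl C)\ne0$.
\end{lemma}

\begin{proof}
There are integers $\alpha_e$ with $a(\cl x)=\sum_e\alpha_ex(e)$ for all flows $x$ in $D'$: take $0$ on a spanning forest, and use the fundamental cycles for the other arcs. By linear programming duality,
\begin{equation}\label{dual}
\max_{P(D')}a=\min\Bigl\{\sum_vy_v\Bigm|y\ge0,\ \ y_v+\pi_v-\pi_u\ge\alpha_{uv}\text{ for all arcs }uv\Bigr\}.
\end{equation}
In the variables $\pi_v$ and $\pi_v+y_v$, all constraints are difference constraints with integral data. So the minimum is attained by an integral $y$. Summing along a cycle $C$ gives $\sum_{v\in V(C)}y_v\ge a(\cl C)$. Thus the support of $y$ has size at most $\max_{P(D')}a$ and meets every cycle with $a(\cl C)>0$. Repeat the argument for $-a$.
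\end{proof}

\begin{proposition}[Khinchine's Flatness Theorem; see \cite{KL}]\label{flat}
There is a non-decreasing function $\omega(d)=\Ocal(d^2)$ with the following property. Every convex body in $\R^d$ that is disjoint from $\Z^d$ has width at most $\omega(d)$ along some non-zero linear function that is integral on $\Z^d$.
\end{proposition}

\begin{theorem}\label{surfaceEP}
Every digraph of Euler genus at most $g$ has an $f_{\ref{surfaceEP}}(g)$-certificate, where $f_{\ref{surfaceEP}}(g)=15+24g\,\omega(2g)$. For fixed $g$, it can be found in polynomial time.
\end{theorem}

\begin{proof}
We may assume that $g\ge1$ and that $D$ has a cycle. Let $k$ be the largest positive integer such that $P(D)$ contains a non-zero point of $2k\Lambda$, or $0$ if there is none. By Lemma~\ref{pack}, $D$ has a packing of size $k'=\max\{k,1\}$. Put $m=2k+2\le4k'$. Then $P(D)\cap m\Lambda=\{0\}$.

Start with $D'=D$. While $P=P(D')$ is not $\{0\}$, proceed as follows. Let $L$ be the linear span of $P$. Then $P$ is a convex body in $L$, and $\Lambda\cap L$ is a full lattice in $L$ and a direct summand of $\Lambda$. Let $p\in P$ have maximum Euclidean norm. The set $\frac13(2p+P)$ lies in $P$, and it avoids $0$ because $-2p\notin P$. So $\frac1{3m}(2p+P)$ contains no lattice point.

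By Proposition~\ref{flat}, there is a linear function $a$, integral on $\Lambda$ and non-zero on $L$, along which $P$ has width at most $3m\,\omega(2g)$. Delete from $D'$ the set given by Lemma~\ref{hit}. The new polytope lies in $L\cap\ker a$, so its dimension is smaller.

After at most $2g$ rounds we have deleted at most $24g\,\omega(2g)\,k'$ vertices, and $\cl C=0$ for every remaining cycle $C$. The class $\cl C$ projects to twice the class of $C$ in $\Sigma$. By \eqref{inject}, $C$ is zero in $H_1(\Sigma^\circ;\Z)$, and hence also modulo $2$. By Lemma~\ref{null} and Proposition~\ref{planar}, $D'$ has a $15$-certificate. Add the deleted vertices to its feedback vertex set, and keep the larger of the two packings.

For the running time, we use that mixed-integer programs with a fixed number of integer variables are solvable in polynomial time \cite{Len}. To find $k\le|V(D)|$ and a corresponding unit circulation $x$, solve $\cl x=2kz$ with $z\in\Z^{2g}$, under each of the constraints $\pm z_i\ge1$ in turn. To find $a\in\Z^{2g}$, minimize the sum of the programs \eqref{dual} for $a$ and $-a$ subject to $a(\cl C)\ge1$. Here $C$ ranges over cycles that span the cycle spaces of the strong components of $D'$, and $\alpha$ is linear in $a$. The proofs of Lemmas~\ref{pack} and~\ref{hit} are constructive.
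\end{proof}

\subsection{A ratio that does not depend on the surface}

We now make all strong components planar at a cost of at most the optimum. We search for a dual graph of bounded treewidth, in the spirit of Colin de Verdi\`ere's algorithm for multicuts \cite{CdV}.

Let $D$ be connected, have non-negative vertex weights, and be cellularly embedded in an orientable surface $\Sigma$ with $g\ge1$ handles. We define an embedded multigraph $M$ whose nodes are the faces and the vertices of $D$. For each arc $e$, it has a \emph{dual edge} $e^*$ crossing $e$, oriented from $\mathrm{right}(e)$ to $\mathrm{left}(e)$. For each corner of a face, it has a \emph{radial edge} from the face to the vertex at that corner. Every face of $M$ is a triangle, formed by some $e^*$ and two radial edges at an end of $e$.

A function on $E(M)$ is \emph{one-way} if it is non-negative on all dual edges. It \emph{uses} a vertex of $D$ if it is non-zero on a radial edge at that vertex. A \emph{barrier} is a $4g$-tuple of one-way flows whose classes \emph{positively span} $H_1(\Sigma;\R)$, meaning that every class is a non-negative combination of them.

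\begin{lemma}\label{barrier}
If $F$ contains every vertex used by a barrier, then every strong component of $D-F$ is planar.
\end{lemma}

\begin{proof}
Let $C$ be a cycle of $D-F$. Its intersection number with a flow $z$ of the barrier is $\sum_{e\in C}z(e^*)\ge0$. So $C$ has non-negative intersection number with every class, and is therefore null-homologous. As $H_1(\Sigma;\Z)$ is free, Lemma~\ref{null} applies.
\end{proof}

\begin{lemma}\label{smallbarrier}
For every feedback vertex set $F$ of $D$ there is a barrier with values in $\{-1,0,1\}$ that uses only vertices of $F$ and whose supports together form a graph of treewidth $\Ocal(g)$.
\end{lemma}

\begin{proof}
Call a subgraph $H$ of $M$ \emph{good} if it contains no vertex of $V(D)\setminus F$ and every homology class is represented by a one-way flow in $H$.

Good subgraphs exist. Indeed, represent a given class by a flow on the dual edges. Choose $\rho\colon V(D)\to\R$ that increases strictly along the arcs of $D-F$. The function $(uv)^*\mapsto\rho(v)-\rho(u)$ is a null-homologous flow. By adding a large multiple of it, we make the flow non-negative on $e^*$ for all arcs $e$ of $D-F$. Every other arc $e$ has an end $v\in F$, and we reroute the flow on $e^*$ along the two radial edges of its triangle at $v$.

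Let $H$ be a minimal good subgraph. Take one-way flows in $H$ representing the vectors of a basis and their negatives. By minimality, their supports cover $E(H)$. So their sum is null-homologous and is positive on every dual edge of $H$. It is therefore the boundary $\partial\pi$ of a real function $\pi$ on the faces of $H$, where $\partial\pi(e)=\pi(\mathrm{left}(e))-\pi(\mathrm{right}(e))$. After a small perturbation, $\pi$ is injective and $\partial\pi$ is still positive on every dual edge of $H$.

\smallskip
\noindent\emph{Claim.} No cycle $Q$ of $H$ bounds a closed disc $\Delta$ that contains another cycle $Q'$ of $H$ in its interior. (These are cycles in the undirected sense.)
\smallskip

\noindent\emph{Proof of Claim.} Suppose otherwise. Let $\varphi$ be a face of $H$ in the subdisc of $\Delta$ bounded by $Q'$. Among the other faces that share an edge with $\varphi$, let $\varphi'$ minimize $|\pi(\varphi')-\pi(\varphi)|$. Let $E_0\ne\emptyset$ be the set of edges between $\varphi$ and $\varphi'$. These edges lie in the interior of $\Delta$.

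Obtain $\pi'$ from $\pi$ by changing the value at $\varphi$ to $\pi(\varphi')$. Then $\partial\pi'$ vanishes on $E_0$. By the choice of $\varphi'$ and the injectivity of $\pi$, it is positive on all dual edges of $H-E_0$.

Take any flow in $H$ and reroute its part inside $\Delta$ along $Q$. Since $\Delta$ is a disc, this gives a homologous flow in $H-E_0$. Adding a large multiple of $\partial\pi'$ makes it one-way, without changing its class or using $E_0$. So $H-E_0$ is good, contrary to minimality. This proves the claim.
\smallskip

A wall of sufficiently large constant order has a cycle disjoint from its perimeter. By the claim and Proposition~\ref{wall}, $H$ has treewidth $\Ocal(g)$.

By flow decomposition, every one-way flow in $H$ is a non-negative combination of one-way flows in $H$ with values in $\{-1,0,1\}$. So the classes of the latter positively span $H_1(\Sigma;\R)\cong\R^{2g}$. By Steinitz's theorem, a positively spanning set in $\R^d$ has a positively spanning subset of size at most $2d$. Take such a subset and pad it with zero flows.
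\end{proof}

\begin{lemma}\label{dp}
For fixed $g$, we can find in polynomial time a set that contains all vertices used by some barrier and weighs no more than an optimal feedback vertex set.
\end{lemma}

\begin{proof}
Let $k=\Ocal(g)$ be the treewidth bound of Lemma~\ref{smallbarrier}. A tree--cotree decomposition gives $2g$ simple cycles in the dual of $M$ that form a homology basis. Let $\lambda(e)\in\{-1,0,1\}^{2g}$ record their signed crossings with $e\in E(M)$. In suitable coordinates, the class of a flow $z$ is $\sum_ez(e)\lambda(e)$.

Consider pairs $(\mathbf z,B)$, where $\mathbf z=(z_1,\dots,z_{4g})$ is a tuple of integral one-way functions that are conserved at all nodes outside $B\subseteq V(M)$. The \emph{state} of the pair consists of $B$, the excesses of the $z_i$ at the nodes of $B$, and the vectors $\sum_ez_i(e)\lambda(e)$. We admit only states in which $|B|\le k+1$ and all numbers have absolute value at most $|E(M)|$. There are polynomially many such states. We derive pairs, with costs, by three rules.
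\begin{enumerate}
\item If $\mathbf z$ has values in $\{-1,0,1\}$ and is supported on one edge, and $B$ is the set of ends of that edge, derive $(\mathbf z,B)$ at cost $0$.
\item From $(\mathbf z,B)$ and $(\mathbf z',B')$ derive $(\mathbf z+\mathbf z',B\cup B')$, adding the costs.
\item If all excesses at $v\in B$ vanish, derive $(\mathbf z,B\setminus\{v\})$ from $(\mathbf z,B)$. If $v\in V(D)$, \emph{pay} its weight.
\end{enumerate}
The state of the result depends only on the states of the inputs and on the node removed, if any. Costs are non-negative and additive. So Knuth's generalization of Dijkstra's algorithm \cite{Knu} finds a cheapest derivation of every state in polynomial time, together with the set of vertices it pays for.

Among the states with $B=\emptyset$ whose $4g$ vectors positively span $\R^{2g}$, take a cheapest one and output the vertices paid for. By induction, every vertex used by a derived tuple is in $B$ or has been paid for. Thus the output contains all vertices used by a barrier.

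To bound the cost, apply Lemma~\ref{smallbarrier} to an optimal feedback vertex set $F$. Process a tree decomposition of the support from the leaves. Add each edge once, and remove a node from $B$ when leaving its topmost bag. All states that occur are admissible, and the derivation pays only for vertices of $F$, at most once each.
\end{proof}

\begin{theorem}\label{surfaceapprox}
On every fixed surface, the minimum-weight feedback vertex set problem has a polynomial-time $8$-approximation. On orientable surfaces the ratio is $4$.
\end{theorem}

\begin{proof}
In the orientable case, treat each connected component separately, with the cellular embedding defined by its rotation system. Unless this embedding is spherical, delete the set given by Lemma~\ref{dp}. By Lemma~\ref{barrier}, we can finish with Proposition~\ref{planar}. The ratio is $1+3$.

In the non-orientable case, solve the lifted instance in the orientable double cover. Preimages and projections of feedback vertex sets are feedback vertex sets, so this loses at most a factor of $2$.
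\end{proof}

\section{The lower bound for arcs and weights}\label{lowersec}

\begin{proof}[Proof of Theorem~\ref{lower}]
We define digraphs $W_i$, each with a source $s$ and a sink $s'$. The digraph $W_0$ is a single \emph{light} arc $s\to s'$. For $i\ge1$, take $m$ disjoint copies of $W_{i-1}$, with sources $s_j$ and sinks $s'_j$ for $j\in\Z_m$. Add new vertices $s$ and $s'$ and the \emph{heavy} arcs
\[s\to s_j,\qquad s'_j\to s',\qquad s'_j\to s_{j+1}\qquad(j\in\Z_m).\]

The underlying graph of $W_i$, with the edge $ss'$ added, has treewidth at most $4$. Indeed, once the edges $s_js'_j$ are added, the vertices $s_j,s'_j,s,s'$ span a cycle plus two vertices. The copies are glued to this graph along the edges $s_js'_j$, and we use induction.

There are $m^i$ light arcs. By induction, every path from $s$ to $s'$ uses a light arc, and every light arc is the only light arc of some such path. A cycle of $W_i$ either lies in one copy or traverses all $m$ copies from source to sink. Hence every cycle has at least $m$ light arcs.

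Let $A$ be a set of light arcs meeting every cycle of $W_i$. For some $j$, it must meet all paths from $s_j$ to $s'_j$ in the $j$-th copy, so it contains all light arcs of that copy. It also meets all cycles of the other $m-1$ copies. By induction, $A$ omits at most $(m-1)^i$ light arcs. For $i=m$ this gives
\[|A|\ge m^m-(m-1)^m\ge m^m/2.\]

Obtain $D_1$ from $W_m$ by replacing each heavy arc with $m^m$ parallel paths of length two. Counting light arcs shows that $D_1$ has at most $m^{m-1}$ arc-disjoint cycles. A set of fewer than $m^m$ arcs leaves one replacement path of each heavy arc intact. If it meets all cycles of $D_1$, then its light arcs meet all cycles of $W_m$, so there are at least $m^m/2$ of them.

Obtain $D_2$ from $W_m$ by subdividing each light arc with a vertex of weight $1$ and giving weight $m^m$ to all other vertices. Every feedback vertex set weighs at least $m^m/2$. Putting $1/m$ on each subdivision vertex gives a fractional solution of weight $m^{m-1}$. Neither modification raises the treewidth above $4$.
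\end{proof}

\section{Putting the pieces together}\label{together}

Let $D$ be a $K_t$-minor-free digraph with underlying graph $G$. Take $b$, $(T,\beta)$, and the sets $X_u$ from Proposition~\ref{gmst}, root $T$, and set $w=f_{\ref{key}}(b)$.

For a node $u$, let $\sigma(u)$ be the adhesion set between $u$ and its parent, and let it be empty if $u$ is the root. Let $V_u$ be the set of vertices that occur only in bags of the subtree rooted at $u$. Then $N_G(V_u)\subseteq\sigma(u)$. Moreover, $V_u$ is the disjoint union of $\beta(u)\setminus\sigma(u)$ and the pairwise non-adjacent sets $V_{u'}$ for the children $u'$ of $u$.

\paragraph{The surface digraph.}
Let $U\subseteq V_u$ be such that $D[U\cap V_{u'}]$ is acyclic for every child $u'$. We define a digraph $S=S(u,U)$, possibly with loops, on the vertex set
\[B=(U\cap\beta(u))\setminus X_u.\]
It contains the arcs of $D[B]$. For every other ordered pair $x,y\in B$, with $x=y$ allowed, we add an arc $xy$ if $D$ has a walk from $x$ to $y$ whose interior is non-empty and lies in $U\cap V_{u'}$ for some child $u'$. We fix one such walk and say that $u'$ \emph{owns} the arc. Both ends of an arc owned by $u'$ lie in $\sigma(u')\cap B$, which has at most three vertices.

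\begin{lemma}\label{reduce}
The digraph $S=S(u,U)$ has the following properties.
\begin{enumerate}
\item Its Euler genus is at most $b$.
\item A packing of size $k$ in $S$ yields, in polynomial time, a packing of size at least $k/4$ in $D[U]$.
\item $\tau(S)\le3\tau(D[U])$.
\item If $F$ is a feedback vertex set of $S$, then $\dtw(D[U]-F)<w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each $\sigma(u')$ is a clique of $G_u$. So, apart from loops, the underlying graph of $S$ is a subgraph of $G_u-X_u$.

(2) Replacing owned arcs by their walks turns each cycle of $S$ into a closed walk of $D[U]$. Disjoint cycles give disjoint walks unless some child $u'$ owns an arc of each. For two cycles that are not loops, this would require four vertices in $\sigma(u')\cap B$. So we are done if at least $k/4$ of the cycles are not loops. Otherwise more than $3k/4$ are loops. Each child owns at most three of them, and we keep one for each owner.

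(3) Let $F^*$ be a feedback vertex set of $D[U]$. Take $F^*\cap B$, and add $\sigma(u')\cap B$ for each child $u'$ with $F^*\cap V_{u'}\ne\emptyset$. This set has at most $3|F^*|$ vertices. A cycle of $S$ avoiding it would give a closed walk of $D[U]$ avoiding $F^*$.

(4) Let $X=X_u\cap U$. The sets $U\cap V_{u'}$ are acyclic and pairwise non-adjacent, so every cycle of $D[U]-X$ meets $B$. Its vertices in $B$ form a cycle of $S$, and so one of them is in $F$. Hence $X$ is a feedback vertex set of $D[U]-F$. By Observation~\ref{torso},
\[\bdim(D[U]-F,X)\le\bdim(G,X_u)\le b,\]
and Lemma~\ref{key} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We peel. While $D[R]$ has a cycle, take a deepest node $u$ such that $D[R\cap V_u]$ has one, and let $U=R\cap V_u$. Then $S=S(u,U)$ is defined.

Theorem~\ref{surfaceEP} gives an $f_{\ref{surfaceEP}}(b)$-certificate for $S$, with feedback vertex set $F_1$. By Lemma~\ref{reduce}(2), we obtain a packing $\mathcal C_1$ of $D[U]$ with $|F_1|\le4f_{\ref{surfaceEP}}(b)\,|\mathcal C_1|$. By Lemma~\ref{reduce}(4) and Lemma~\ref{bounded}(i), we obtain a $(3w+2)$-certificate $(F_2,\mathcal C_2)$ for $D[U]-F_1$. Let $\mathcal C$ be the larger of $\mathcal C_1$ and $\mathcal C_2$. Since $D[U]$ has a cycle, $F_1\cup F_2$ is non-empty, and hence so is $\mathcal C$.

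A cycle of $D[R]$ that meets $U$ either meets $\sigma(u)$ or lies within $U$. So $U$ and $F=\sigma(u)\cup F_1\cup F_2$ form a valid step. We have $|F|\le f_{\ref{main}}(t)\,|\mathcal C|$ for
\begin{equation}\label{constant}
f_{\ref{main}}(t):=b+4f_{\ref{surfaceEP}}(b)+3w+2.
\end{equation}
There are at most $|V(D)|$ steps, each taking polynomial time. Observation~\ref{peel} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{approx}]
We peel again, and find feedback vertex sets of size less than $b$ by exhaustive search. If $\tau(D[R])<b$, we finish by solving $D[R]$ optimally. Otherwise, take a deepest node $u$ such that $U=R\cap V_u$ satisfies $\tau_U:=\tau(D[U])\ge b$. We compute three sets.
\begin{itemize}
\item Let $F_0$ be the union of minimum feedback vertex sets of the digraphs $D[R\cap V_{u'}]$, over the children $u'$ of $u$. These digraphs are disjoint, so $|F_0|\le\tau_U$.
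\item Let $F_1$ be the feedback vertex set of $S(u,U\setminus F_0)$ given by Theorem~\ref{surfaceapprox}. By Lemma~\ref{reduce}(3), $|F_1|\le24\tau_U$.
\item Let $F_2$ be the feedback vertex set of $D[U]-F_0-F_1$ given by Lemma~\ref{reduce}(4) and Lemma~\ref{bounded}(ii). Then $|F_2|\le2\tau_U$.
\end{itemize}
As before, $U$ and $F=\sigma(u)\cup F_0\cup F_1\cup F_2$ form a valid step. Since $|\sigma(u)|\le b\le\tau_U$, we have $|F|\le28\tau_U$. Observation~\ref{peel} completes the proof.
\end{proof}

\section{Discussion}

We showed that excluding a minor makes the Erd\H{o}s--P\'osa function of directed cycles linear. The proof never examines the inside of a vortex: the undirected measure of \cite{TW} is enough to control directed treewidth. As one consequence, an $n$-vertex $K_t$-minor-free digraph with no cycle shorter than $\ell$ has a feedback vertex set of size at most $f_{\ref{main}}(t)\cdot n/\ell$.

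\paragraph{Dependence on the excluded minor.}
By \eqref{constant}, $f_{\ref{main}}(t)=\Ocal\bigl(b^3+f_{\ref{dgt}}(8(b+1)^4)\bigr)$. Polynomial bounds in Propositions~\ref{gmst} and~\ref{dgt} thus give a polynomial $f_{\ref{main}}$. Such bounds have recently been obtained for the GMST \cite{GSW} and for the Directed Grid Theorem (see \cite{CILNS}). We have not tracked them through our argument, and we do not know the true order of growth.

\paragraph{Weights.}
Theorems~\ref{main} and~\ref{approx} concern cardinalities. Theorem~\ref{lower} shows that the weighted analogue of the first is false. We leave open whether the weighted problem has a constant-factor approximation on every proper minor-closed class. By Theorem~\ref{lower}, such an algorithm cannot be analyzed against the standard relaxation.

\paragraph{Directed minors.}
Our hypothesis restricts the underlying graph. It would be interesting to know whether $\tau=\Ocal(\nu)$ holds for every proper class of digraphs that is closed under butterfly minors.

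\end{document}
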